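# Smooth images of toric varieties are toric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Occhetta and Wiśniewski: a smooth complex projective variety that is the image of a complete toric variety is toric. The proof also covers complete non-projective varieties and gives a logarithmic version. We compare the generator of the canonical module of the Cox ring with the invariant volume form of a toric cover. This decomposes the Cox ring as a tensor product of singly graded rings and reduces the problem to the known case of Picard number one.

## 1. Introduction

We work over $\mathbb C$. Toric varieties are normal.

Lazarsfeld [La] solved a problem of Remmert and Van de Ven by showing that every smooth projective image of $\mathbb P^n$ is a projective space. Occhetta and Wiśniewski proposed the following generalization (see [OW] and [AWZ1, Conjecture 2]).

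**Conjecture.** A smooth projective variety $X$ admitting a surjective morphism from a complete toric variety is toric.

The morphism is not assumed to respect any group action. To our knowledge, the best previous results are the following.

* The conjecture holds if $X$ has Picard number one (Occhetta–Wiśniewski [OW]).
* It holds for surfaces and Fano threefolds (Achinger–Witaszek–Zdanowicz [AWZ1, AWZ2]). Totaro [To] reproved the Fano threefold case and extended it to positive characteristic.
* It holds for threefolds of Picard number two with $-K_X$ nef (Sarkar [Sa]).
* In general, $X$ satisfies Bott vanishing, and the conjecture would follow from a conjectural classification of varieties whose Frobenius lifts modulo $p^2$ [AWZ1].

We prove the conjecture in a stronger form.

**Theorem A.** *Let $f\colon Z\to X$ be a surjective morphism from a complete toric variety to a smooth complete variety. Then $X$ is toric.*

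*The toric structure on $X$ can be chosen so that a prime divisor $D\subset X$ is torus-invariant whenever all divisorial components of $f^{-1}(D)$ are torus-invariant.*

For example, a smooth quotient of a complete toric variety by any finite group of automorphisms is toric. For $X=\mathbb P^n$, the second assertion says that such divisors $D$ are linearly independent hyperplanes. Their linearity for $n=3$ is recorded in [Sa].

Theorem A follows from a structure theorem that allows singularities.

**Theorem B.** *Let $X$ be a normal complete variety that is the image of a complete toric variety. Assume that its smooth locus has trivial étale fundamental group. Then $\operatorname{Cl}(X)$ is free of finite rank, and*
$$\operatorname{Cox}(X)\cong A_1\otimes\cdots\otimes A_s .$$
*Here each $A_i=\bigoplus_{k\ge0}A_{i,k}$ is a factorial ring admitting a finite graded extension to a toric ring, and $A_{i,k}$ has degree $k\lambda_i$ for some $\lambda_i\in \operatorname{Cl}(X)$.*

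### Method

Hashimoto and Kurano [HK] use the fact that the spectrum of a Noetherian Cox ring is a torus torsor over the smooth locus of $X$, up to codimension two. From this they show, for projective $X$, that its canonical module is free on a homogeneous generator $\omega$ of degree $-K_X$.

This generator is our main tool. When $X$ is a toric image, $\operatorname{Cox}(X)$ has a finite extension to a toric ring. There we can write $\omega=J\theta$, where $\theta$ is the invariant volume form and $J$ is a Laurent polynomial. Truncating $J$ to a suitable face gives a modified trace map. This map turns a toric vector field upstairs into the generator of a $\mathbb G_m$-action on the Cox ring. Such actions eventually split the ring.

Recognizing toric varieties through their Cox rings is a familiar strategy; see [BMSZ] and, for Galois endomorphisms, [JL]. Trace maps were applied to toric images in [KT, To], and divisors with toric preimage play a role in [To, Sa].

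Besides standard facts, we use the following result.

**Theorem** ([OW, Theorem 1]). *A smooth projective variety of Picard number one that is the image of a complete toric variety is a projective space.*

## 2. Admissible algebras

### 2.1. Definitions

A *graded algebra* is a finitely generated $\mathbb C$-domain $R=\bigoplus_{\lambda\in\Lambda}R_\lambda$, where $\Lambda$ is a finite-dimensional $\mathbb Q$-vector space. We always require that $R_0=\mathbb C$ and that some linear form $\ell_0$ on $\Lambda$ is positive on every $\lambda\ne0$ with $R_\lambda\ne0$. Then each $R_\lambda$ is finite-dimensional and $R^\times=\mathbb C^\times$. The grading amounts to a torus action.

A normal finitely generated domain is *simply connected* if its fraction field has no nontrivial finite extension unramified over all height one primes. By purity of the branch locus, this means that the smooth locus of its spectrum has trivial étale fundamental group. We shall use that étale fundamental groups of smooth complex varieties commute with products.

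A *toric cover* of a graded algebra $R$ is a finite injective graded homomorphism
$$R\hookrightarrow S=\mathbb C[\sigma\cap M].$$
Here $M$ is a lattice, $\sigma\subset M_{\mathbb R}$ is a full-dimensional rational polyhedral cone, and $S$ is graded by a homomorphism $\deg\colon M\to\Lambda$.

**Definition.** A graded algebra is *admissible* if it is factorial, is simply connected, and has a toric cover.

In Sections 2–5, $R$ is admissible with toric cover $S$. We write
$$n=\dim R,\qquad K=\operatorname{Frac}R,\qquad L=\operatorname{Frac}S,\qquad d=[L:K],\qquad N=\operatorname{Hom}(M,\mathbb Z).$$
The trace and norm of $L/K$ are $\operatorname{Tr}$ and $\operatorname{Nm}$. A *monomial prime* is a prime element of $R$ that equals a monomial $\chi^m$ of $S$.

For $s\in L$, write its characteristic polynomial over $K$ as
$$x^d+a_1(s)x^{d-1}+\dots+a_d(s).$$
Since $R$ is normal and the grading torus acts compatibly on $R$ and $S$,
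$$s\in S_\lambda\ \Longrightarrow\ a_k(s)\in R_{k\lambda}. \tag{1}$$
In particular $\ell_0(\deg m)>0$ for $0\neq m\in\sigma\cap M$, since otherwise $\chi^m$ would be algebraic over $\mathbb C$. Hence $\sigma$ and $\deg(\sigma)$ are pointed cones.

### 2.2. Valuations

A *valuation* will mean a positive rational multiple of a divisorial valuation. This class is preserved by restriction and extension along finite field extensions.

Let $v$ be a valuation of $K$. For an extension $w$ of $v$ to $L$, let $d_w$ be the degree of the extension of completions. Factoring the characteristic polynomial over the completion of $K$ gives
$$v(a_k(s))\ge k\min_w w(s),\qquad v(\operatorname{Nm}s)=\sum_w d_w\,w(s), \tag{2}$$
where $w$ runs over the finitely many extensions of $v$. Likewise, for constants $c_w\in\mathbb C$,
$$w(s-c_w)>0\text{ for all }w\ \Longrightarrow\ v\Big(\operatorname{Tr}s-\sum_w d_wc_w\Big)>0. \tag{3}$$

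A nonzero $w\in N_{\mathbb Q}$ defines a *toric valuation*
$$w\Big(\sum c_m\chi^m\Big)=\min\{\langle w,m\rangle:c_m\ne0\}.$$
For a fixed nonzero Laurent polynomial $s$, the function $w\mapsto w(s)$ is concave. For a face $\varphi$ of $\sigma$, let $\mathfrak q_\varphi\subset S$ be the prime ideal spanned by the monomials outside $\varphi$. The center of $w\in\sigma^\vee$ on $S$ is $\mathfrak q_{\sigma\cap w^\perp}$.

For a nonzero rational top form $\eta$ and a valuation $w=c\operatorname{ord}_E$, put
$$A_\eta(w)=c\,(\operatorname{ord}_E\eta+1).$$
Then $A_{s\eta}(w)=w(s)+A_\eta(w)$. By the Hurwitz formula, $A_\eta(w)=A_\eta(w|_K)$ if $\eta$ comes from $K$.

Let $\theta$ be the wedge product of the forms $d\chi^m/\chi^m$, with $m$ running through a basis of $M$. Then $A_\theta$ is the log discrepancy function of a toric variety with its full boundary. Such a pair is log canonical, and its log canonical places are the toric valuations. That is,
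$$A_\theta(w)\ge0,\ \text{ with equality if and only if $w$ is toric.} \tag{4}$$

### 2.3. Graded faces

A face $\varphi$ of $\sigma$ is *graded* if $\varphi=\sigma\cap(\ell\circ\deg)^\perp$ for a linear form $\ell$ on $\Lambda$ that is nonnegative on $\deg(\sigma)$. In this case put
$$S_\varphi=\mathbb C[\varphi\cap M],\qquad R_\varphi=R\cap S_\varphi=\bigoplus_{\ell(\lambda)=0}R_\lambda,\qquad K_\varphi=\operatorname{Frac}R_\varphi .$$
An intersection of graded faces is graded.

**Lemma 1.** *Let $\varphi$ be a graded face.*

1. *Every divisor in $R$ of a nonzero element of $R_\varphi$ lies in $R_\varphi$. Hence $R_\varphi$ is factorial, and its prime elements are prime in $R$.*
2. *$K_\varphi$ is algebraically closed in $K$.*
3. *$R_\varphi$ is admissible, with toric cover $S_\varphi$.*
4. *If $\psi$ is a graded face with $\varphi\cap\psi=0$, then $\operatorname{span}\varphi\cap\operatorname{span}\psi=0$.*

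*Proof.* The ring $R_\varphi$ is the degree zero part of a nonnegatively graded domain. This gives part 1 and shows that $R_\varphi$ is finitely generated and integrally closed in $R$.

If $y\in K$ is algebraic over $K_\varphi$, then $by$ is integral over $R_\varphi$ for some $0\neq b\in R_\varphi$. So $by\in R$, and hence $by\in R_\varphi$. This gives part 2.

Taking degree zero parts shows that $S_\varphi$ is finite over $R_\varphi$. Let $K'/K_\varphi$ be a finite extension unramified over all height one primes of $R_\varphi$. By part 2, $K'\otimes_{K_\varphi}K$ is a field. By part 1, a height one prime of $R$ contracts to a prime of $R_\varphi$ of height at most one. So this field is unramified over all height one primes of $R$. Thus $K'=K_\varphi$, which gives part 3.

For part 4, writing a fraction in lowest terms and using part 1 shows that $K_\varphi\cap K_\psi=\mathbb C$. Let $m\in M$ lie in both spans. Then $\chi^m$ is algebraic over both $K_\varphi$ and $K_\psi$. So are the coefficients of its minimal polynomial over $K$. By part 2 these coefficients lie in $K_\varphi\cap K_\psi=\mathbb C$. Hence $m=0$. ∎

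### 2.4. The canonical module and the Jacobian

The canonical module of $R$ is the module of rational $n$-forms regular in codimension one. It is reflexive of rank one, hence free. Fix a generator $\omega$. It is unique up to a scalar, so it is homogeneous for every grading of $R$. Define the *Jacobian* $J\in L$ of the toric cover by
$$\omega=J\theta .$$

**Lemma 2.** *Let $E$ be a prime divisor of $\operatorname{Spec}S$, with ramification index $e$ over $\operatorname{Spec}R$. Then $\operatorname{ord}_EJ=e$ if $E$ is toric, and $\operatorname{ord}_EJ=e-1$ otherwise. In particular, $J$ is a homogeneous element of $S$ supported in the interior of $\sigma$.*

*If $J_1\in S$ is supported in the interior of $\sigma$, then $\operatorname{Tr}(sJ_1/J)\in R$ for all $s\in S$.*

*Proof.* We have $\operatorname{ord}_E\omega=e-1$. Also $\operatorname{ord}_E\theta$ is $-1$ for toric $E$ and $0$ otherwise. This gives the formulas for $\operatorname{ord}_EJ$. Homogeneity follows from that of $\omega$ and $\theta$.

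In both cases $\frac1e\operatorname{ord}_E(sJ_1/J)>-1$. By (2), the trace has order greater than $-1$, hence at least $0$, at every height one prime of $R$. ∎

## 3. Monomial primes split off

**Theorem 3.** *Let $g$ be a monomial prime. Then $R=B[g]$ is a polynomial ring over an admissible graded subalgebra $B$. All other monomial primes of $R$ lie in $B$, and they are monomials in a common toric cover of $B$.*

*Proof.* Write $g=\chi^{m_g}$ and $J'=J/g$.

**Step 1. Choice of a face.** For a facet $F$ of $\sigma$, let $n_F\in N$ be the primitive inner normal. It is the order of vanishing along the corresponding toric divisor. Since $g$ is prime in $R$, the number $n_F(g)$ is either $0$ or the ramification index of that divisor. By Lemma 2,
$$J'\in S,\qquad\text{and}\qquad n_F(J')=0\iff n_F(g)>0. \tag{5}$$

Choose a face $\varphi$ that is minimal among the faces meeting the support of $J'$. Since $g$ is not a unit, some facet meets this support, so $\varphi\ne\sigma$. Let $J'_\varphi$ be the sum of the terms of $J'$ with exponent in $\varphi$. By minimality, it is supported in the relative interior of $\varphi$.

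Let $\tau=\sigma^\vee\cap\varphi^\perp$, and let $\tau^\circ$ be the set of rational points in its relative interior. The cone $\tau$ is generated by the $n_F$ with $F\supset\varphi$. So (5) gives
$$\langle w,m_g\rangle>0\quad\text{for all }0\neq w\in\tau. \tag{6}$$

Put
$$\varepsilon=J'_\varphi/J'=gJ'_\varphi/J,\qquad \Phi(s)=\operatorname{Tr}(\varepsilon s).$$
By Lemma 2, $\Phi\colon S\to R$ is an $R$-linear map preserving degrees. In particular, $c:=\Phi(1)$ is a constant.

**Step 2. Conjugate valuations.** Let $w\in\tau^\circ$, and let $w'$ be any extension of $w|_K$ to $L$. Since $S$ is integral over $R$, the valuation $w'$ is nonnegative on $S$. The form $\omega/g=J'\theta$ comes from $K$, so
$$w'(J')+A_\theta(w')=w(J')+A_\theta(w)=0 .$$
By (4) and (5), $w'$ is toric and $w'(J')=0$.

Let $\varphi'=\sigma\cap w'^\perp$. Both $\mathfrak q_{\varphi'}$ and $\mathfrak q_\varphi$ lie over $\mathfrak p:=\mathfrak q_\varphi\cap R$. If $\varphi'\supset\varphi$, then $\varphi'=\varphi$ by incomparability, so $w'\in\tau^\circ$. Otherwise $w'$ is positive on the relative interior of $\varphi$. Therefore
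$$w'(\varepsilon-1)>0\ \text{ if }w'\in\tau^\circ,\qquad w'(\varepsilon)>0\ \text{ if }w'\notin\tau^\circ. \tag{7}$$

Let $\mathcal E(w)$ be the set of extensions of $w|_K$ that lie in $\tau^\circ$. By (3) and (7),
$$c=\sum_{w'\in\mathcal E(w)}d_{w'}>0\qquad\text{for every }w\in\tau^\circ .$$

**Step 3. There is $w\in\tau^\circ\cap N$ with $\mathcal E(w)=\{w\}$.** Define the barycenter
$$\beta(w)=\frac1c\sum_{w'\in\mathcal E(w)}d_{w'}\,w'\in\tau^\circ .$$
We claim that for each finite set $\Omega\subset\tau^\circ$ and each $m\in\sigma\cap M$, there is $0\ne y\in R$ with
$$w(y)=c\,\langle\beta(w),m\rangle\qquad\text{for all }w\in\Omega. \tag{8}$$

To see this, work in the semilocal ring $S_{\mathfrak p}$. Choose $s$ congruent to $\chi^m$ modulo a high power of $\mathfrak q_\varphi$, and congruent to $1$ modulo the other maximal ideals. For $w\in\Omega$, we then have $w'(s)=\langle w',m\rangle$ for $w'\in\mathcal E(w)$, and $w'(s)=0$ for the other extensions of $w|_K$. By (2), $\operatorname{Nm}s\in R_{\mathfrak p}$ satisfies (8). Clearing a denominator in $R\setminus\mathfrak p$ does not change its values. This proves the claim.

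Take any $w_1\in\tau^\circ$ and put $w=\beta(w_1)$. Then $\beta(w')=w$ for all $w'\in\mathcal E(w_1)$. Apply (8) with $\Omega=\mathcal E(w_1)\cup\{w\}$. Concavity gives
$$c\,\langle\beta(w),m\rangle=w(y)\ \ge\ \frac1c\sum_{w'\in\mathcal E(w_1)}d_{w'}\,w'(y)=c\,\langle w,m\rangle .$$
This holds for all $m\in\sigma\cap M$, so $\beta(w)-w\in\tau$. Since $g\in K$, all members of $\mathcal E(w)$ agree on $m_g$. Hence $\beta(w)-w$ vanishes on $m_g$, and (6) gives $\beta(w)=w$.

Now let $0\ne r\in R$, and pick $m$ in its support with $\langle w,m\rangle=w(r)$. For $w'\in\mathcal E(w)$ we have
$$\langle w',m\rangle\ge w'(r)=w(r).$$
The weighted average of these inequalities is an equality, so each of them is an equality.

Let $w''$ be a rational point of the convex hull of $\mathcal E(w)$. Then $w''(r)\le\langle w'',m\rangle=w(r)$, and $w''(r)\ge w(r)$ by concavity. Thus $w''$ extends $w|_K$. There are only finitely many extensions, so the convex hull is a point. Finally, rescale $w$ so that it lies in $N$.

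**Step 4. A new grading of $R$.** Fix this $w$ and put $v=w|_K$. Define a derivation $\xi$ of $S$ by $\xi(\chi^m)=\langle w,m\rangle\chi^m$, and put
$$\delta=c^{-1}\,\Phi\circ\xi|_R .$$
Since $\Phi$ is $R$-linear, $\delta$ is a derivation of $R$. It preserves each $R_\lambda$.

Let $0\neq r\in R$ and $j=v(r)$. Then
$$\delta r-jr=c^{-1}\operatorname{Tr}\big(\varepsilon\,(\xi r-jr)\big).$$
We have $w(\varepsilon)=0$ and $w(\xi r-jr)>j$. Any other extension $w'$ of $v$ is toric, so $w'(\xi r-jr)\ge w'(r)=j$. Moreover $w'(\varepsilon)>0$, by (7) and Step 3. Hence (2) gives
$$v(\delta r-jr)>j. \tag{9}$$

The valuation $v$ takes finitely many values on $R_\lambda\setminus0$. By (9), $R_\lambda$ is killed by $\delta(\delta-1)\cdots(\delta-k)$ for large $k$. So the eigenspaces of $\delta$ form an algebra grading
$$R=\bigoplus_{j\ge0}R^{(j)},$$
compatible with the $\Lambda$-grading. By (9) again, $v=j$ on $R^{(j)}\setminus0$.

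If a monomial $\chi^m$ lies in $R$, then $\delta\chi^m=\langle w,m\rangle\chi^m$. In particular, $g$ is homogeneous of positive weight. Put $B=R^{(0)}$.

**Step 5. A new toric cover.** Let $\operatorname{in}_w(s)$ denote the part of $s\in S$ of lowest $w$-weight. Define a linear map $\iota\colon R\to S$ by $\iota(r)=\operatorname{in}_w(r)$ for $0\neq r\in R^{(j)}$. This is an injective ring homomorphism. It respects the $\Lambda$-grading, sends $R^{(j)}$ to weight $j$, and fixes all monomials lying in $R$.

Put
$$\sigma'=\{m\in\sigma:\ \langle w,m\rangle\le\langle w',m\rangle\text{ for all extensions $w'$ of $v$}\}.$$
An exponent $m$ of $\operatorname{in}_w(r)$ satisfies $\langle w,m\rangle=v(r)\le\langle w',m\rangle$. So $\iota(R)\subset\mathbb C[\sigma'\cap M]$.

Let $m\in\sigma'\cap M$ and $j=\langle w,m\rangle$. By (2), $v(a_k(\chi^m))\ge kj$. Let $b_k$ be the component of $a_k(\chi^m)$ in $R^{(kj)}$. The weight $dj$ part of the characteristic equation of $\chi^m$ reads
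$$\chi^{dm}+\sum_k\iota(b_k)\chi^{(d-k)m}=0.$$
Hence $\mathbb C[\sigma'\cap M]$ is finite over $\iota(R)$. It has dimension $n$, so it is a toric cover. Moreover $\sigma'\cap w^\perp=\varphi$.

We compute its Jacobian $J_{\rm new}$. Choose algebraically independent $r_1,\dots,r_n\in R$ that are homogeneous for the new grading. Then $dr_1\wedge\dots\wedge dr_n=a\omega$, where $0\neq a\in R$ is homogeneous for that grading too.

For $s_1,\dots,s_n\in S$, write $ds_1\wedge\dots\wedge ds_n=\operatorname{Jac}(s)\,\theta$. Then
$$\operatorname{Jac}(r)=aJ,\qquad \operatorname{Jac}(\iota r)=\iota(a)J_{\rm new}.$$
The second expression is nonzero. It is the component of the first in the lowest possible weight, namely $\sum v(r_i)$. Therefore
$$J_{\rm new}=\operatorname{in}_w(J)=gJ'_\varphi .$$

From now on we use the new cover, and $S,\sigma,d,J,\operatorname{Nm}$ refer to it. For the grading by $\Lambda\oplus\mathbb Q$, the face $\varphi$ is graded, $B=R_\varphi$, and $J\in gS_\varphi$. By Lemma 1, $B$ is admissible with toric cover $S_\varphi$.

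**Step 6. Units in the Galois closure.** Put
$$M_0=M\cap\operatorname{span}\varphi,\qquad K_0=\operatorname{Frac}B,\qquad L_0=\operatorname{Frac}S_\varphi .$$
By (5) for the new cover, $n_F(g)>0$ for every facet $F\supset\varphi$. Hence $M=(\sigma\cap M)+M_0+\mathbb Zm_g$.

Let $U$ be the multiplicative set generated by $g$ and $B\setminus0$. Then
$$U^{-1}S=L_0[t_1^{\pm1},\dots,t_q^{\pm1}],$$
where the $t_i$ are monomials whose exponents give a basis of $M/M_0$. The element $J$ is a unit of this ring. By Lemma 2, $L/K$ is unramified over every height one prime of $U^{-1}R$.

Let $\widetilde L$ be the Galois closure of $L/K$, with Galois group $G$. Let $\widetilde L_0$ be the algebraic closure of $K_0$ in $\widetilde L$, and let $C$ be the integral closure of $U^{-1}R$ in $\widetilde L$. Both are $G$-stable.

The extension $\widetilde L/K$ is also unramified over the height one primes of $U^{-1}R$. By purity, $C$ is finite étale over $U^{-1}S$. A connected finite étale cover of a torus over $\overline{L_0}$ is dominated by a power map. So $C$ embeds over $U^{-1}S$ into $\overline{L_0}[t_1^{\pm1/e},\dots,t_q^{\pm1/e}]$ for some $e$. Consequently,
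$$\text{every unit of $C$ has a positive power of the form }\chi^{m'}/a,\quad m'\in M,\ a\in\widetilde L_0^\times. \tag{10}$$

**Step 7. For all $\gamma\in G$ and $m\in M$, we have $\gamma(\chi^m)/\chi^m\in\widetilde L_0$.** The elements $\gamma$ with this property for all $m$ form a subgroup. Since $R$ is simply connected, $G$ is generated by the inertia groups of the valuations $\nu$ of $\widetilde L$ lying over prime elements $p$ of $R$. So we may assume that $\gamma$ lies in such an inertia group.

By Step 6, that group is trivial unless $pR$ meets $U$. By Lemma 1, we may therefore assume that $p=g$ or $p\in B$.

In both cases $p$ is an eigenvector for the torus $H=\operatorname{Hom}(M/M_0,\mathbb C^\times)$ acting on $S$. Since $H$ is connected, it preserves each component of the divisor of $p$. Thus $\nu|_L$ is $H$-invariant. For $m'\in M\setminus M_0$ and $b_j\in L_0$, it follows that
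$$\nu\Big(\sum_jb_j\chi^{jm'}\Big)=\min_j\nu\big(b_j\chi^{jm'}\big). \tag{11}$$
Indeed, the summands are eigenvectors for distinct characters of $H$. So each is a $\mathbb C$-linear combination of $H$-translates of the sum.

Let $y=\gamma(\chi^m)/\chi^m\in C^\times$. Then $\nu(y)=0$. The residue of $y$ is a root of unity, because taking this residue defines a homomorphism on the finite inertia group. By (10), some positive power of $y$ has the form $\chi^{m'}/a$ and has residue $1$. That is,
$$\nu(\chi^{m'}-a)>\nu(\chi^{m'})=\nu(a). \tag{12}$$

Consider
$$P(x)=\prod_{\eta\in\operatorname{Gal}(\widetilde L/L)}(x-\eta a).$$
Its coefficients lie in $L\cap\widetilde L_0=L_0$. If $m'\notin M_0$, then (11) and Gauss's lemma give
$$\sum_\eta\nu(\chi^{m'}-\eta a)=\nu\big(P(\chi^{m'})\big)=\sum_\eta\min\{\nu(\chi^{m'}),\nu(\eta a)\}.$$
Each term on the left is at least the corresponding term on the right. By (12), the inequality is strict for $\eta=1$. This is a contradiction. So $m'\in M_0$, and hence $y\in\widetilde L_0$.

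**Step 8. Conclusion.** By Step 7, $\operatorname{Nm}(\chi^m)\in L_0^\times\chi^{dm}$ for every $m\in M$. This norm is a unit of $U^{-1}R$. By factoriality and Lemma 1, it lies in $K_0^\times g^{\mathbb Z}$. Hence $dM\subset M_0+\mathbb Zm_g$.

Since $\varphi\neq\sigma$, we get $\dim B=\dim\varphi=n-1$. So the prime ideal $\bigoplus_{j>0}R^{(j)}$ has height one. It contains $g$, and therefore equals $gR$. Induction on the weight gives $R=B[g]$, and the weights show that $g$ is transcendental over $B$.

Any other monomial prime is homogeneous by Step 4 and is not divisible by $g$. So it lies in $B$. It is still a monomial by Step 5. ∎

## 4. From valuations to gradings

A *refinement* of the grading of $R$ is a grading by a space $\Lambda'$ that induces the given one through a linear map $\Lambda'\to\Lambda$.

**Proposition 4.** *Let $v$ be a $\mathbb Z$-valued valuation of $K$ that is nonnegative on $R$. Suppose that all its extensions $w_1,\dots,w_h$ to $L$ are toric. Then the grading of $R$ has a refinement by $\Lambda\oplus\mathbb Q$ for which $R$ is admissible and every nonzero element of degree $(\lambda,j)$ has value $j$.*

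*Proof.* The ideals $F^j=\{r\in R:v(r)\ge j\}$ are graded, because $w_1$ is toric. Put
$$\widetilde R=\bigoplus_{j\in\mathbb Z}F^{j}u^{-j}\subset R[u^{\pm1}].$$
Let $\widetilde S\subset S[u^{\pm1}]$ be the toric ring of the cone
$$\widetilde\sigma=\{(m,j)\in\sigma\times\mathbb R:\ \langle w_i,m\rangle+j\ge0\text{ for all }i\},$$
where $(m,j)$ corresponds to $\chi^mu^j$. Then $\widetilde R\subset\widetilde S$.

If $\chi^mu^j\in\widetilde S$, then $a_k(\chi^m)u^{kj}\in\widetilde R$ by (2). So $\widetilde S$ is integral over $\widetilde R$. By the Artin–Tate lemma, $\widetilde R$ is finitely generated. For large $b$, the form $b\,\ell_0(\deg m)+j$ is positive on $\widetilde\sigma\setminus0$. Thus $\widetilde R$ is a $(\Lambda\oplus\mathbb Q)$-graded algebra with toric cover $\widetilde S$.

The quotient $\widetilde R/u\widetilde R=\bigoplus_j F^j/F^{j+1}$ is a domain, so $u$ is prime. Also $\widetilde R[u^{-1}]=R[u^{\pm1}]$. By Nagata's criterion, $\widetilde R$ is factorial.

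A finite extension of $K(u)$ unramified over all height one primes of $\widetilde R$ gives a connected étale cover of $(\operatorname{Spec}R)_{\rm reg}\times\mathbb G_m$. So it is $K(u^{1/e})$ for some $e$. Since it is unramified over the prime $u$, we have $e=1$. Hence $\widetilde R$ is admissible.

Now $u$ is a monomial prime. Theorem 3 gives $\widetilde R=B[u]$, with $B$ an admissible $(\Lambda\oplus\mathbb Q)$-graded subalgebra. Setting $u=1$ gives a $\Lambda$-graded isomorphism $B\cong\widetilde R/(u-1)=R$.

A nonzero homogeneous element $ru^{-j}$ of $B$ is not divisible by $u$ in $\widetilde R$, so $v(r)=j$. Transport the grading of $B$ to $R$ and change the sign of its last coordinate. ∎

## 5. The structure of admissible algebras

Call an admissible algebra *singly graded* if it has positive dimension and is graded by nonnegative integers whose greatest common divisor is $1$.

**Theorem 5.** *Every admissible algebra $R$ is a tensor product $A_1\otimes\dots\otimes A_s$ of singly graded admissible algebras, with $A_{i,k}\subset R_{k\lambda_i}$ for some $\lambda_i\in\Lambda$.*

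*Proof.* We use induction on $n$. For $n=0$ take $s=0$.

The *rank* of a grading is the dimension of the span of the degrees that occur. It is at most $n$, because elements with linearly independent degrees are algebraically independent. It suffices to prove the theorem for a refinement. So we may assume that the degrees span $\Lambda$ and that no admissible refinement has larger rank.

If the rank is one, we rescale the grading and are done. Otherwise fix a toric cover $S$. If there is a monomial prime, we are done by Theorem 3 and induction. So assume that $\dim\Lambda\ge2$ and that there is no monomial prime.

**Claim 1.** *Let $w\in\sigma^\vee$ be a toric valuation such that all extensions of $w|_K$ are toric. Then the face $\sigma\cap w^\perp$ is graded.*

Rescale $w$ and apply Proposition 4. The resulting refinement cannot have larger rank. So there is a linear form $\ell$ with $w(r)=\ell(\lambda)$ for all $0\neq r\in R_\lambda$.

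Let $m\in\sigma\cap M$. In the characteristic equation of $\chi^m$, two nonzero terms must have the same value. By (1), there are $k\ne k'$ with
$$k\,\ell(\deg m)+(d-k)\langle w,m\rangle=k'\ell(\deg m)+(d-k')\langle w,m\rangle .$$
Thus $w=\ell\circ\deg$, which proves the claim.

Choose an extremal ray of $\deg(\sigma)$, and let $\psi\subset\sigma$ be its preimage. This is a graded face different from $0$ and $\sigma$. Let $\mathcal F$ be the set of faces $\varphi$ that are maximal subject to $\varphi\cap\psi=0$.

**Claim 2.** *Every $\varphi\in\mathcal F$ is graded.*

Choose $\lambda\neq 0$ on the extremal ray, sufficiently divisible that:

* $R_{k\lambda}=(R_\lambda)^k$ for all $k\ge1$;
* each extremal ray of $\psi$ contains a lattice point of degree $\lambda$.

Put $I=R_\lambda R$ and $I'=S_\lambda S$. The ideal $I'$ is monomial, and its minimal primes are the $\mathfrak q_\varphi$ with $\varphi\in\mathcal F$.

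By (1), $a_k(s)\in I^k$ for $s\in S_\lambda$. So the Rees algebra of $I'$ is finite over that of $I$. Hence the normalized blow-up $V'$ of $I'$ is finite over the normalized blow-up $W'$ of $I$. The variety $V'$ is toric, and $I'$ defines an invariant Cartier divisor $\Delta$ on it. Its support is the preimage of the divisor defined by $I$ on $W'$.

Given $\varphi\in\mathcal F$, some component $E$ of $\Delta$ has center $\mathfrak q_\varphi$ on $S$. The extensions of $\operatorname{ord}_E|_K$ correspond to the prime divisors of $V'$ lying over the image of $E$ in $W'$. These are components of $\Delta$, hence toric. Now apply Claim 1.

**Claim 3.** *The set $\mathcal F$ has only one element.*

Let $h=\dim\psi$, and let $x_1,\dots,x_h$ be a homogeneous system of parameters of $S_\psi$. The ideal $(x_1,\dots,x_h)S$ has the same radical as $I'$. Krull's height theorem gives $\dim\varphi\ge n-h$ for $\varphi\in\mathcal F$. Claim 2 and part 4 of Lemma 1 give the opposite inequality.

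The ring $S$ is Cohen–Macaulay [Ho], so $S/(x_1,\dots,x_h)$ is Cohen–Macaulay too. By Hartshorne's theorem [Ha], the spectrum of a Cohen–Macaulay local ring is connected in codimension one. Apply this at the vertex, which lies on every component. If $\mathcal F$ has more than one element, we obtain $\varphi,\varphi'\in\mathcal F$ such that $\varphi\cap\varphi'$ is a facet of $\varphi$.

The kernel of the graded projection $R_\varphi\to R_{\varphi\cap\varphi'}$ is then a height one prime, say $pR_\varphi$. Take $m\in M$ in $\varphi\setminus\varphi'$. By (1), every $a_k(\chi^m)$ lies in this kernel. So $p$ divides $\chi^{dm}$ in $S$, and $p$ is a scalar multiple of a monomial. It is prime in $R$ by Lemma 1. This contradicts our assumption and proves the claim.

Let $\mathcal F=\{\varphi\}$. Every extremal ray of $\sigma$ lies in $\psi$ or in $\varphi$. So $\sigma=\psi+\varphi$, and the two spans are complementary. Therefore $S_\psi\otimes S_\varphi\to S$ is injective and finite, and it is an isogeny on the open tori.

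Put $A=R_\psi$ and $B=R_\varphi$. It follows that $A\otimes B\to R$ is injective and finite. By generic étaleness of $A\subset S_\psi$ and $B\subset S_\varphi$, there are nonzero $a\in A$ and $b\in B$ such that $S[1/ab]$ is étale over $(A\otimes B)[1/ab]$.

So a height one prime of $R$ is unramified over $A\otimes B$ if it does not contain $ab$. If it does contain $ab$, then by Lemma 1 it is generated by an element of $A$ or of $B$. Its ramification index is again $1$.

The ring $A\otimes B$ is normal and simply connected, since $A$ and $B$ are. Hence $R=A\otimes B$. Both factors are admissible of smaller dimension, and induction finishes the proof. ∎

## 6. Cox rings of toric images

We recall standard facts from [ADHL, §§1.4–1.6]; for projective varieties see also [EKW] and [HK, §3]. Let $X$ be normal and complete. Suppose that $\operatorname{Cl}(X)$ is free on the classes of divisors $D_1,\dots,D_\rho$. Then
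$$R=\operatorname{Cox}(X)=\bigoplus_{b\in\mathbb Z^\rho}H^0\Big(X,\mathcal O_X\big(\textstyle\sum b_iD_i\big)\Big)\,t^b$$
is factorial, with fraction field $\mathbb C(X)(t_1,\dots,t_\rho)$. A section defining a prime divisor is a prime element.

Let $T=\operatorname{Hom}(\operatorname{Cl}(X),\mathbb C^\times)$. If $R$ is finitely generated, there is a $T$-stable open subset $\widehat X\subset\operatorname{Spec}R$ that is a $T$-torsor over $X_{\rm reg}$. Its complement has codimension at least two.

**Proposition 6.** *Let $X$ be as in Theorem B, with a surjection $f\colon Z\to X$ from a complete toric variety. Then $\operatorname{Cl}(X)$ is free of finite rank and $\operatorname{Cox}(X)$ is admissible.*

*There is a toric cover with the following property. If all divisorial components of $f^{-1}(D)$ are invariant, where $D$ is a prime divisor, then $D$ is defined by a monomial prime.*

*Proof.* Let $Z\to Z'\to X$ be the Stein factorization. By Blanchard's lemma [BSU, Proposition 4.2.1], the action of a connected algebraic group descends along a proper morphism $\pi$ with $\pi_*\mathcal O=\mathcal O$. So $Z'$ is toric. Every prime divisor of $Z'$ is the image of a prime divisor of $Z$. We may therefore replace $Z$ by $Z'$ and assume that $f$ is finite.

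The group $\operatorname{Cl}(X)$ is torsion-free, since a nonzero torsion class would give a nontrivial étale cover of $X_{\rm reg}$. As $f_*f^*$ is multiplication by $\deg f$, this group embeds in the finitely generated group $\operatorname{Cl}(Z)$. So it is free of finite rank.

With $R$ as above, put
$$S=\bigoplus_{b\in\mathbb Z^\rho}H^0\Big(Z,\mathcal O_Z\big(\textstyle\sum b_if^*D_i\big)\Big)\,t^b\ \supset\ R .$$
Each $f^*D_i$ is linearly equivalent to an invariant divisor. Hence $S\cong\mathbb C[\sigma\cap(M_Z\oplus\mathbb Z^\rho)]$, where $M_Z$ is the character lattice of $Z$. The cone $\sigma$ is defined by one linear inequality for each invariant prime divisor of $Z$. A section whose zero divisor is invariant is a scalar multiple of a monomial.

Let $s\in H^0(Z,\mathcal O_Z(f^*D))$. Apply (2) to the extension $\mathbb C(Z)/\mathbb C(X)$. It shows that the $k$-th coefficient of the characteristic polynomial of $s$ lies in $H^0(X,\mathcal O_X(kD))$. So $S$ is integral over $R$, and $R$ is finitely generated by the Artin–Tate lemma.

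Since $\dim R=\dim X+\rho$, the cone $\sigma$ is full-dimensional. We have $R_0=\mathbb C$, and a nonzero class and its negative cannot both be effective. So the degrees of $R$ span a pointed cone. Thus $R$ is a graded algebra with toric cover $S$.

It remains to show that $R$ is simply connected. The homotopy sequence of $\widehat X\to X_{\rm reg}$ shows that the étale fundamental group of $\widehat X$ is a quotient of that of $T$, hence abelian. So it suffices to exclude cyclic extensions $K(y^{1/e})$ unramified over all height one primes. In such an extension, the divisor of $y$ is divisible by $e$. Since $R$ is factorial and $R^\times=\mathbb C^\times$, the element $y$ is an $e$-th power. ∎

Theorem B follows from Proposition 6 and Theorem 5. The $\lambda_i$ are integral classes because the degrees occurring in $A_i$ have greatest common divisor $1$.

## 7. Proof of Theorem A

The variety $X$ is smooth, complete and unirational. Its étale fundamental group is therefore trivial, by Serre's theorem [Se] and birational invariance. So Proposition 6 applies.

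Let $g_1,\dots,g_k$ be the monomial primes defining the finitely many divisors $D$ in the statement. Apply Theorem 3 to them in turn, and then apply Theorem 5. We obtain a decomposition
$$\operatorname{Cox}(X)=A_1\otimes\dots\otimes A_s$$
in which each $\mathbb C[g_j]$ is one of the factors.

Put $W_i=\operatorname{Spec}A_i$, with vertex $0$, and $W=\prod W_i$. The torus $\mathbb G_m^s$ acts on $W$, and $T$ acts through the characters $\lambda_1,\dots,\lambda_s$. The open set $\widehat X\subset W$ is a $T$-torsor over $X$.

For $I\subset\{1,\dots,s\}$, let
$$W_I=\{y\in W:\ y_i\ne0\iff i\in I\}.$$
This set is irreducible. Write $W_*$ for $W_{\{1,\dots,s\}}$. For $y\in W_*$, let $y_I\in W_I$ be obtained by setting the coordinates outside $I$ to $0$.

Call $I$ *active* if $W_I$ meets $\widehat X$. Since $T$ acts freely on $\widehat X$, the $\lambda_i$ with $i\in I$ then span $\operatorname{Cl}(X)_{\mathbb Q}$.

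**Lemma 7.**

1. *If $I$ is active, then $W_I\subset\widehat X$.*
2. *Each index $i$ lies in an active set $I$ for which $(\lambda_j)_{j\in I}$ is linearly independent.*

*Proof.* For a cocharacter $\mu$ of $T$, put $\bar\mu=(\langle\mu,\lambda_i\rangle)_i\in\mathbb Z^s$. For $b\in\mathbb Z^s$, put $I(b)=\{i:b_i=0\}$. We first prove the following.

$(*)$ *Let $a\in\mathbb Z^s$ and $y(t)\in W_*(\mathbb C[[t]])$. Suppose that $t^ay(t)$ is a $\mathbb C((t))$-point of $\widehat X$. Then there is $\mu$ such that $b=a+\bar\mu$ has nonnegative entries and $y(0)_{I(b)}\in\widehat X$.*

By completeness, the image of $t^ay(t)$ in $X$ extends to a $\mathbb C[[t]]$-point. This point lifts to the torsor $\widehat X$. The lift differs from $t^ay(t)$ by an element of $T(\mathbb C((t)))$. After changing the lift by an element of $T(\mathbb C[[t]])$, we may assume that this element is a cocharacter $\mu$. So $t^by(t)$ is a $\mathbb C[[t]]$-point of $\widehat X$. Since each $y_i(0)\ne0$, we have $b\ge0$, and the closed point is $y(0)_{I(b)}$. This proves $(*)$.

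For part 1, let $z\in W_I$. Choose an arc through $z$ with generic point in $\widehat X\cap W_*$. After replacing $t$ by a power, the arc has the form $t^ay(t)$, with $y(t)\in W_*(\mathbb C[[t]])$. Here $a_i$ is the minimum of $\operatorname{ord}_t(x)/\deg x$ over homogeneous generators $x$ of $A_i$. We have $a\ge0$, $I(a)=I$ and $z=y(0)_I$.

Let $b$ be given by $(*)$. Both $I$ and $I(b)$ are active. So for general $y'\in W_*$, both $t^ay'$ and $t^by'$ are $\mathbb C[[t]]$-points of $\widehat X$. Their images in $X$ agree generically, hence also at $t=0$, because $X$ is separated. Thus $y'_I$ and $y'_{I(b)}$ lie in one $T$-orbit, and $I=I(b)$. Therefore $z=y(0)_{I(b)}\in\widehat X$.

For part 2, define for each active $I$ the rational polyhedral cone
$$C_I=\{a\in\mathbb Q^s:\ a+\bar\mu\ge0\text{ and }(a+\bar\mu)|_I=0\text{ for some rational cocharacter }\mu\}.$$
Apply $(*)$ to a constant point $y\in W_*\cap\widehat X$. It shows that these cones cover $\mathbb Q^s$. If $(\lambda_j)_{j\in I}$ is dependent, then $C_I$ lies in a hyperplane. The cones are closed, so those with independent $(\lambda_j)_{j\in I}$ already cover $\mathbb Q^s$.

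Choose one of them containing $-e_i$, where $e_i$ is the $i$-th standard basis vector. If $i\notin I$, the corresponding $\mu$ vanishes on $\lambda_j$ for all $j\in I$, so $\mu=0$. This contradicts $-e_i+\bar\mu\ge0$. Hence $i\in I$. ∎

The set $W_*$ is dense, so Lemma 7 gives $W_*\subset\widehat X$. Since $\widehat X$ is smooth, each $W_i\setminus0$ is smooth.

Next, $\mathbb G_m$ acts freely on $W_i\setminus0$. Suppose that $\zeta\in\mathbb C^\times$ fixes a point of it, and take $I\ni i$ as in part 2 of Lemma 7. By linear independence, some $h\in T$ satisfies $\lambda_i(h)=\zeta$ and $\lambda_j(h)=1$ for $j\in I\setminus\{i\}$. This $h$ fixes a point of $W_I\subset\widehat X$. So $h=1$ and $\zeta=1$.

We now show that each $A_i$ is a polynomial ring generated in degree one. If $\dim A_i=1$, this follows from normality.

Suppose that $\dim A_i\ge2$. Then $W_i\setminus0$ is a $\mathbb G_m$-torsor over $Y_i=\operatorname{Proj}A_i$, so $Y_i$ is smooth and projective. Since $A_i$ is factorial, $\operatorname{Pic}(Y_i)$ is generated by the ample line bundle $\mathcal O(1)$ of this torsor. By normality,
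$$A_i=\bigoplus_{k\ge0}H^0(Y_i,\mathcal O(k)).$$
Taking $\operatorname{Proj}$ of a toric cover of $A_i$ gives a surjection onto $Y_i$ from a projective toric variety. By the theorem of Occhetta and Wiśniewski, $Y_i$ is a projective space. Hence $A_i$ is a polynomial ring generated in degree one.

Choose a basis of each $A_{i,1}$. This identifies $W$ with an affine space on which $T$ acts as a subtorus of the diagonal torus $\mathbb T$. By Lemma 7, $\widehat X$ is a union of sets $W_I$, so it is $\mathbb T$-stable. Therefore $\mathbb T/T$ acts on $X=\widehat X/T$, with a dense open orbit isomorphic to $\mathbb T/T$. Thus $X$ is toric.

Finally, the $g_j$ are among the coordinates, up to scalars. So the divisors they define are invariant. ∎

## References

[ADHL] I. Arzhantsev, U. Derenthal, J. Hausen, A. Laface, *Cox Rings*, Cambridge University Press, 2015.

[AWZ1] P. Achinger, J. Witaszek, M. Zdanowicz, *Global Frobenius liftability I*, J. Eur. Math. Soc. 23 (2021); arXiv:1708.03777.

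[AWZ2] P. Achinger, J. Witaszek, M. Zdanowicz, *Global Frobenius liftability II: surfaces and threefolds*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023).

[BMSZ] M. Brown, J. McKernan, R. Svaldi, H. Zong, *A geometric characterization of toric varieties*, Duke Math. J. 167 (2018).

[BSU] M. Brion, P. Samuel, V. Uma, *Lectures on the Structure of Algebraic Groups and Geometric Applications*, Hindustan Book Agency, 2013.

[EKW] E. J. Elizondo, K. Kurano, K.-i. Watanabe, *The total coordinate ring of a normal projective variety*, J. Algebra 276 (2004).

[Ha] R. Hartshorne, *Complete intersections and connectedness*, Amer. J. Math. 84 (1962).

[HK] M. Hashimoto, K. Kurano, *The canonical module of a Cox ring*, Kyoto J. Math. 51 (2011).

[Ho] M. Hochster, *Rings of invariants of tori, Cohen–Macaulay rings generated by monomials, and polytopes*, Ann. of Math. 96 (1972).

[JL] Z. Jiang, Y. Luo, *Varieties admitting polarized Galois endomorphisms*, arXiv:2610.05248.

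[KT] T. Kawakami, B. Totaro, *Endomorphisms of varieties and Bott vanishing*, arXiv:2302.11921.

[La] R. Lazarsfeld, *Some applications of the theory of positive vector bundles*, in Complete Intersections (Acireale, 1983), Lecture Notes in Math. 1092, Springer, 1984.

[OW] G. Occhetta, J. A. Wiśniewski, *On Euler–Jaczewski sequence and Remmert–Van de Ven problem for toric varieties*, Math. Z. 241 (2002); arXiv:math/0105166.

[Sa] S. Sarkar, *Images of toric varieties and amplified endomorphism of weak Fano threefolds*, arXiv:2506.16325.

[Se] J.-P. Serre, *On the fundamental group of a unirational variety*, J. London Math. Soc. 34 (1959).

[To] B. Totaro, *Endomorphisms of Fano 3-folds and log Bott vanishing*, arXiv:2305.18660.
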